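\documentclass[leqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[defn]{Remark}
\newtheorem{convention}[defn]{Convention}
\newtheorem{no}[defn]{}
\numberwithin{equation}{defn}

\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sA}{\mathcal A}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sH}{\mathcal H}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sO}{\mathcal O}
\newcommand{\sV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\e}{\epsilon}
\newcommand{\ol}{\overline}
\newcommand{\Spec}{\operatorname{Spec}}
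\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\et}{\text{\rm\'et}}

\begin{document}

\title{The Beilinson--Lichtenbaum theorem with modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the motivic complexes with modulus and invertible finite coefficients with truncations of relative \'etale cohomology. Arbitrary singularities are allowed along the modulus. In mixed characteristic the comparison is one of pro-systems and includes the residue characteristic. It yields a wildly ramified reciprocity isomorphism in all degrees for arithmetic schemes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $B$ be the spectrum of a field or of an excellent Dedekind domain. Let $X$ be an integral $B$-scheme of finite type and $D$ an effective Cartier divisor on $X$, with complement $j:U\to X$. Binda and Saito \cite{BS} attach to $(X,D)$ complexes of sheaves $\Z(r)_{X|D}$, made of algebraic cycles satisfying a modulus condition that goes back to \cite{BE} (see \ref{no:BS}). Their restrictions to $U$ are Bloch's complexes $\Z(r)_U$. If $U$ is smooth over $B$ and $n$ is invertible on $U$, the Beilinson--Lichtenbaum theorem gives $\Z(r)_U/n\cong\tau^{\le r}R\alpha_*\mu_n^{\otimes r}$, where $\alpha$ is the map from the \'etale to the Nisnevich site. Since $\Z(r)_{X|D}$ is meant to compute the cohomology of the pair $(X,D)$, the same formula should hold for it with $j_!\mu_n^{\otimes r}$ in place of $\mu_n^{\otimes r}$. We prove this.

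\begin{thm}\label{thm:BL}
Suppose that $U$ is smooth over $B$ and that $n$ is invertible on $U$. For every $r\ge0$ the natural maps
\[
\tau^{\le r}R\alpha_*\,j_!\mu_n^{\otimes r}\;\cong\; j_!\Z(r)_U/n\longrightarrow \Z(r)_{X|mD}/n\qquad(m\ge1)
\]
in $D(X_\Nis)$ induce isomorphisms of pro-systems on all cohomology sheaves. If $B$ is the spectrum of a field, each of these maps is an isomorphism; in particular $\Z(r)_{X|D}/n\cong j_!\mu_n^{\otimes r}$ on $X_\et$.
\end{thm}

Nothing is assumed about the singularities of $X$ along $D$, or about those of $D$. In mixed characteristic the pro-system is necessary (see Remark \ref{rmk:sharp}).

The method also applies to cycles on proper schemes. Let $F$ be a number field and $\pi:X\to B=\Spec\sO_F$ proper and flat. As is customary for higher Chow groups over a Dedekind ring, we sheafify on the base, here for the Nisnevich topology, and put
\[
\CH^r(X|D,i;\Z/n)=H^{2r-i}(B_\Nis,\pi_*\Z(r)_{X|D}\otimes\Z/n).
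\]

\begin{thm}\label{thm:CFT}
Let $d=\dim X$, and let $D$ be the divisor of a positive integer $N$ divisible by $n$, such that $U=X[1/N]$ is smooth over $B$. Suppose that $n$ is odd or that $F$ is totally imaginary. For $r\ge d$ and $i\ge0$ there is an isomorphism of pro-groups
\[
\{\CH^r(X|mD,i;\Z/n)\}_m\cong H^{2r-i}(X_\et,j_!\mu_n^{\otimes r}).
\]
In particular, for all $i\ge0$,
\[
\varprojlim_m\CH^d(X|mD,i;\Z/n)\cong\operatorname{Hom}(H^{i+1}(U_\et,\Z/n),\Z/n).
\]
\end{thm}

For $i=0$ the last group is $\pi_1^{\rm ab}(U)/n$. It is described by the class field theory of Kato and Saito \cite{KaS}, and over finite fields Kerz and Saito \cite{KS16} describe it by zero-cycles with modulus. Concerning Theorem \ref{thm:BL}, the complex of weight one on a smooth variety is computed in \cite[\S4]{BS}. In higher weight, R\"ulling and Saito \cite{RS} compare the top cohomology sheaf with relative Milnor $K$-theory for normal crossing pairs, and Miyazaki \cite{Miy} shows that over a field the groups with invertible finite coefficients depend only on the support of $D$. We know of no earlier determination of the whole complex for $r\ge2$.

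Both theorems follow from a vanishing statement over henselian local rings, Theorem \ref{thm:main}. As a pro-system, the cycles with modulus are those which avoid large polydiscs around the cube (\S\ref{sec:cycles}). A moving lemma (\S\ref{sec:moving}) then reduces the problem to the Chow groups of these polydiscs, and we compute the latter by a construction on relative curves (\S\ref{sec:curves}).

Several techniques are borrowed. The moving lemma uses subdivision by monomial maps, due to Bloch \cite{Bl} and Levine \cite{Le01}, and Kai's device \cite{Kai} of making a general displacement highly divisible by the equation of $D$. Cosimplicial neighborhoods of a subscheme occur in \cite{Le07}. The argument on curves is a form of the rigidity argument of Suslin and Gabber \cite{Su}, \cite{Ga}, \cite{SV}. For cycles of codimension one, the translation of the modulus into divisibility of coefficients, and linear interpolation between such equations, are found in \cite[\S4]{BS} and \cite[\S\S5--6]{RY}.

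\begin{convention}
Schemes are separated. Pro-systems are indexed by the integers $m\ge1$. A pro-system of complexes is \emph{pro-acyclic} if each of its homology pro-groups is zero, and \emph{pro-quasi-isomorphism} has the corresponding meaning. We write $\square^i=\A^i$, with coordinates $x_1,\dots,x_i$. A \emph{face} is given by setting some (possibly none) of the coordinates equal to $0$ or $1$, and a \emph{facet} is a face of codimension one. For a face $E$ we denote by $E^\circ$ the complement in $E$ of the smaller faces.
\end{convention}

\section{Cubical objects}

\begin{no}\label{no:cubical}
The complex of a cubical object $G$ in an abelian category is always taken modulo degenerate elements, and is again denoted by $G$. Its formation is exact. We call $G$ \emph{extended} if it is also functorial for the multiplication maps $\square^{i+1}\to\square^i$, which replace two adjacent coordinates by their product. In this case, by \cite[Lem.~1.6]{Le09}, the complex
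\[
NG_i=\bigcap_{j\ge2}\Ker\partial_j^0\cap\bigcap_{j\ge1}\Ker\partial_j^1
\]
maps to $G$ by a homotopy equivalence. A cycle of $NG$ is an element all of whose facets vanish. We apply this in the abelian category of pro-abelian groups.
\end{no}

\begin{lem}\label{lem:edges}
Let $G$ be an extended cubical object, and consider the double complex $G_{a,b}=G_{a+b}$. The inclusions of the row $b=0$ and of the column $a=0$ induce the same map $H_*(G)\to H_*(\Tot G_{\bullet,\bullet})$.
\end{lem}

\begin{proof}
For $a\ge1$, pullback along
\[
\square^a\times\square^{1+b}\to\square^a\times\square^b,\qquad
(x;s,x')\mapsto(x_1,\dots,x_{a-1},sx_a;x')
\]
contracts the column $G_{a,\bullet}$: its face $s=1$ is the identity and its face $s=0$ is degenerate. So the inclusion of the column $a=0$ is a quasi-isomorphism. The sum map $\Tot G_{\bullet,\bullet}\to G$ is a left inverse of both inclusions, and the claim follows.
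\end{proof}

\section{Cycles with modulus}\label{sec:cycles}

\begin{no}\label{no:BS}
Let $D$ be an effective Cartier divisor on an excellent scheme $X$, with complement $U$. An integral closed subscheme $V\subset U\times\square^i$ \emph{has modulus $D$} if
\[
D\le\sum_{j=1}^i\{x_j=\infty\}
\]
on the normalization of its closure in $X\times(\P^1)^i$. Equivalently, for each valuation $w$ of the function field of $V$ having a center on $X$, and a local equation $f$ of $D$ at that center,
\begin{equation}\label{eq:modulus}
w(f)\le\sum_{j=1}^i\max(0,-w(x_j)).
\end{equation}
Those $V$ of codimension $r$ which have modulus $D$ and meet all faces properly generate a cubical group $z^r(X|D,\bullet)$. Up to a change of coordinate on $\P^1$, this is the definition of \cite{BS}. The complex $\Z(r)_{X|D}$ sends an \'etale $X$-scheme $X'$ to $z^r(X'|D_{X'},2r-\bullet)$. A lower index, as in $z_e(X|D,i)$, means that cycles have dimension $e+i$.
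\end{no}

\begin{no}\label{no:setting}
Let $(A,\fm)$ be an excellent henselian local ring, $f\in\fm$, and $Y$ a scheme of finite type over $A[1/f]$. For a point $p$ of an $A$-scheme of finite type lying over $\fp\subset A$, put
\[
\delta(p)=\dim A/\fp+\operatorname{trdeg}(\kappa(p)/\kappa(\fp)).
\]
This is a dimension function, and the dimension of a subset will be the maximum of $\delta$ on it. For faces, tori and cones, $\dim$ keeps its usual meaning.

Fix $e\in\Z$. For a subset $\Omega\subset Y\times\square^i$ stable under generization, let $z_e(\Omega)$ be the free abelian group on the points $p\in\Omega$ with $\delta(p)=e+i$ and
\[
\dim\bigl(\ol{\{p\}}\cap\Omega\cap(Y\times E)\bigr)\le e+\dim E\quad\text{for all faces }E.
\]
If this holds with $\Omega=Y\times\square^i$, we call $\ol{\{p\}}$ \emph{admissible}.

A morphism $\square^s\to\square^i$ over $A[1/f]$ is the composite of its graph and a projection. It therefore defines a pullback of cycles on any open set where the inverse image of the support has at most the expected dimension. These pullbacks are compatible with composition, since intersections with principal divisors commute \cite[Chow Homology]{St}.
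\end{no}

\begin{defn}\label{defn:disc}
The \emph{polydisc} $\Omega_i(m)\subset Y\times\square^i$ is the set of points at which none of the functions
\[
h(f^mx_1,\dots,f^mx_i),\qquad h\in A[y_1,\dots,y_i],\quad h(0)\in A^\times,
\]
vanishes. Thus $\Omega_i(m)=Y\times_A\Spec A[y]_{(\fm,y)}$, with $y_j=f^mx_j$. For a subset $Y'\subset Y$ stable under generization we denote its inverse image by $Y'\times\square^i$, and put
\begin{gather*}
Z_i(Y')=z_e(Y'\times\square^i),\qquad T_i(Y',m)=z_e\bigl((Y'\times\square^i)\cap\Omega_i(m)\bigr),\\
K_i(Y,m)=\Ker\bigl(Z_i(Y)\to T_i(Y,m)\bigr).
\end{gather*}
\end{defn}

\begin{no}\label{no:maps}
A polynomial map $\phi:\square^s\to\square^i$ over $A$ sends $\Omega_s(m)$ into $\Omega_i(m')$ as soon as each $f^{m'}\phi_j$ is an element of the ideal $(\fm,y)\subset A[y]$ evaluated at $y=f^mx$. This holds with $m'\ge m$ if $\deg\phi\le1$, and with $m'\ge2m$ if $\deg\phi\le2$. Hence $T(Y',m)$ and $K(Y,m)$ are pro-systems of cubical groups, and $\{T(Y',m)\}_m$ is an extended cubical pro-group.
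\end{no}

\begin{lem}\label{lem:compare}
Let $X$ be a proper $A$-scheme on which $f$ defines a Cartier divisor $D$, and let $Y=X[1/f]$. For $c\ge\max(i,1)$ we have
\[
z_e(X|cmD,i)\subset K_i(Y,m)\subset z_e(X|mD,i).
\]
\end{lem}

\begin{proof}
Let $V\subset Y\times\square^i$ be integral and closed, with generic point $p$. A valuation of $\kappa(p)$ has a center on $X$ if and only if it is nonnegative on $A$.

Suppose $p\notin\Omega_i(m)$, so that some $h(f^mx)$ as in Definition \ref{defn:disc} vanishes on $V$. As $h(0)$ is a unit, each such valuation satisfies $w(f^mx_j)\le0$ for some $j$. This gives \eqref{eq:modulus} for $f^m$.

Suppose $p\in\Omega_i(m)$. Then $A[y]_{(\fm,y)}$ maps to $\kappa(p)$, and we can choose a valuation $w$ dominating its image. We have $w(f)>0$ and $-w(x_j)<m\,w(f)$ for all $j$. So \eqref{eq:modulus} fails for $f^{cm}$.
\end{proof}

\section{The main theorem}

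\begin{thm}\label{thm:main}
Fix integers $n,m\ge1$ and $v,d,i\ge0$. There is $m'\ge m$ such that for all $(A,f,Y,e)$ as in \ref{no:setting} with $f^v\in nA$ and $\dim Y\le d$, the map
\[
H_i(K(Y,m')/n)\longrightarrow H_i(K(Y,m)/n)
\]
is zero. In particular, in the situation of Lemma \ref{lem:compare} the system $\{z_e(X|mD,\bullet)/n\}_m$ is pro-acyclic whenever $n$ is invertible in $A[1/f]$.
\end{thm}

\begin{rmk}\label{rmk:sharp}
One cannot take $m'=m$. Under the isomorphism $\CH^1(\Q_p,1)\cong\Q_p^\times$, which sends a closed point $x$ to the norm of $1-1/x$, the cycles with modulus $p^m$ over $\Z_p$ map onto $1+p^m\Z_p$. This group is not $p$-divisible.
\end{rmk}

\begin{no}\label{no:uniform}
The independence of $m'$ from the data is handled as follows. We fix $n,v,d$, and say that an assertion on pro-systems holds \emph{uniformly} if it holds for the direct sum of these systems over an arbitrary set of data. Uniform pro-acyclicity is equivalent to the existence of an $m'$ as in the theorem, so it passes to filtered colimits. In the next two sections the only explicit changes of index are $m\mapsto2m$ and $m\mapsto2m+2v$. All remaining steps take place in the category of pro-abelian groups. So all arguments apply verbatim to direct sums, and we write them for a single set of data.
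\end{no}

\section{A moving lemma}\label{sec:moving}

We keep the notation of \ref{no:setting}. The aim of this section is the following.

\begin{prop}\label{prop:moving}
Let $Y'\subset Y$ be stable under generization. The cokernels of
\[
Z(Y)/n\to T(Y',m)/n\qquad\text{and}\qquad Z(Y)/n\to Z(Y')/n
\]
are uniformly pro-acyclic.
\end{prop}

\begin{no}\label{no:toric}
Let $W$ be an $A$-scheme of finite type, $M$ a lattice with dual $M^\vee$, and $V\subset W\times\Spec\Z[M]$ an integral closed subscheme. For a strongly convex rational polyhedral cone $\sigma\subset M^\vee_\Q$, let $\A_\sigma$ be the affine toric scheme and $O_\sigma$ its closed orbit. Let $V_\sigma$ be the closure of $V$ in $W\times\A_\sigma$, and put $V(\sigma)=V_\sigma\cap(W\times O_\sigma)$. We call $\sigma$ \emph{good for $V$} if
\[
\dim V(\sigma)\le\dim V-\dim\sigma .
\]
If $\sigma$ is good and the relative interior of $\sigma'$ lies in that of $\sigma$, then $\sigma'$ is good. Indeed, $V(\sigma')$ maps to $V(\sigma)$, and the fibers of $O_{\sigma'}\to O_\sigma$ have dimension $\dim\sigma-\dim\sigma'$. Over a field the next lemma is familiar from tropical compactifications, cf.\ \cite{Te}.
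\end{no}

\begin{lem}\label{lem:good}
The space $M^\vee_\Q$ is covered by the relative interiors of finitely many cones which are good for $V$.
\end{lem}

\begin{proof}
It suffices to show that every ultrafilter on $M^\vee_\Q$ contains the relative interior of a good cone. Let $M_0$, resp.\ $M_+$, be the set of elements of $M$ which are zero, resp.\ positive, on a member of the ultrafilter. Then $M=M_+\sqcup M_0\sqcup(-M_+)$. Consider the cones $\sigma\subset M_0^\perp$ defined by the nonnegativity of finitely many elements of $M_+$ spanning $(M/M_0)_\Q$. Their relative interiors belong to the ultrafilter, and they have the same closed orbit $O=\Spec\Z[M_0]$. They form a directed family, and the closed sets $V(\sigma)\subset W\times O$ decrease with $\sigma$. So these sets are equal to a fixed set for all $\sigma$ contained in some $\sigma_0$.

Let $\xi\in V(\sigma_0)$. The local rings $\sO_{V_\sigma,\xi}$, for $\sigma\subset\sigma_0$, form a system directed by domination in the function field of $V$. Choose a valuation dominating their union. It is positive on the characters in $M_+$ and zero on those in $M_0$. Hence its rational rank is at least $\operatorname{rank}M/M_0=\dim\sigma_0$. By Abhyankar's inequality \cite{Ab}, the rational rank of a valuation of the fraction field dominating a noetherian local domain is at most the dimension of that domain. Thus
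\[
\dim\sigma_0\le\dim\sO_{V_{\sigma_0},\xi}\le\dim V-\delta(\xi),
\]
and $\sigma_0$ is good.
\end{proof}

\begin{no}\label{no:cubes}
Fix $i\ge1$. Let $\sE$ be the open subscheme of the affine space over $A[1/f]$ with coordinates $\e_j,\e_j'$ $(1\le j\le i)$ on which $\e_j$, $\e_j'$, $1-\e_j'$ and $1-\e_j-\e_j'$ are invertible. By a \emph{cube} we mean a morphism $\phi:\sE\times\square^s\to\square^i$ with the following property.
\begin{equation}\label{eq:flat}
\begin{minipage}{0.8\textwidth}
For each face $E$ of $\square^s$ there is a face $F_E$ of $\square^i$ such that $\phi$ induces a flat map $\sE\times E^\circ\to F_E$.
\end{minipage}
\end{equation}
Faces of cubes are cubes. We consider chains of cubes modulo the degenerate ones and modulo those with values in a facet.

We first subdivide the identity. Write $[p,q]$ for the map $u\mapsto p+u(q-p)$. The square $(u,u')\mapsto p+u(q-p)+uu'(r-q)$ has boundary $\pm([p,q]+[q,r]-[p,r])$. Put
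\[
I_j=[0,\e_j]+[\e_j,1-\e_j']-[1,1-\e_j'].
\]
The squares with $(p,q,r)=(0,1,1-\e_j')$ and $(0,\e_j,1-\e_j')$ give a chain $h_j$ with boundary $[0,1]-I_j$. On each face, each of these maps is either flat or constant equal to $0$ or $1$. So their products over $j$ are cubes. The boundaries of $[0,1]$ and $I_j$ are supported in $\{0,1\}$. Therefore the chain $\sum_j\pm I_1\times\dots\times I_{j-1}\times h_j\times[0,1]^{i-j}$ shows that
\begin{equation}\label{eq:subdivide}
\mathrm{id}_{\square^i}\ \text{is homologous to}\ I_1\times\dots\times I_i .
\end{equation}
\end{no}

\begin{no}\label{no:monomial}
Let $\Phi$ be the set of facets of $\square^i$. For $H=\{x_j=0\}$ put $(x_H,\e_H)=(x_j,\e_j)$, and for $H=\{x_j=1\}$ put $(x_H,\e_H)=(1-x_j,\e_j')$. For a face $G$, let $\Phi(G)$ be the set of facets containing it and $J(G)$ the set of $j$ for which $x_j$ is not constant on $G$. To a face $G$ and a finite subset $\sA\subset\N^{\Phi(G)}\setminus\{0\}$ we attach the map $\phi_{G,\sA}$ in the variables $u_j$ $(j\in J(G))$ and $\lambda_a$ $(a\in\sA)$ given by
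\[
x_j=(1-u_j)\e_j+u_j(1-\e_j')\quad(j\in J(G)),\qquad
x_H=\e_H\prod_{a\in\sA}\lambda_a^{a_H}\quad(H\in\Phi(G)).
\]
To order the variables, we fix a total order on all symbols $u_j$ and $\lambda_a$, $a\in\N^\Phi\setminus\{0\}$. We require that $u_j$ and the two unit vectors belonging to the index $j$ precede those belonging to $j+1$.

The map $\phi_{G,\sA}$ satisfies \eqref{eq:flat}. Indeed, on $E^\circ$ each $\lambda_a$ is zero or invertible. Each coordinate is then either constant equal to $0$ or $1$, or, for fixed $(u,\lambda)$, a smooth function of its own parameters $(\e_j,\e_j')$.

The faces $\lambda_a=0$ of $\phi_{G,\sA}$ have values in a facet. The face $\lambda_a=1$ is $\phi_{G,\sA\setminus\{a\}}$, and the face $u_j=c$ is $\phi_{G\cap\{x_j=c\},\sA}$ for $c=0,1$. These rules define a complex $C$ with basis the pairs $(G,\sA)$, which maps to the chains of cubes. The chain $I_1\times\dots\times I_i$ is the image of a cycle $c_0\in C_i$ in which $(\square^i,\emptyset)$ has coefficient $1$.

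Let $\Sigma$ be a simplicial fan with support $\Q_{\ge0}^\Phi$. We denote by $C^\Sigma\subset C$ the subcomplex spanned by the $(G,\sA)$ for which $\sA$ is the set of primitive generators of a cone of $\Sigma$.
\end{no}

\begin{lem}\label{lem:small}
The cycle $c_0$ is homologous in $C$ to a cycle $c_1\in C^\Sigma$.
\end{lem}

\begin{proof}
Filter both complexes by $\dim G$. After changing signs of basis elements, the graded piece of $C$ belonging to a face $G\ne\square^i$ is the augmented chain complex of the full simplex on $\N^{\Phi(G)}\setminus\{0\}$. That of $C^\Sigma$ is the augmented chain complex of a triangulation of the simplex with vertex set $\Phi(G)$. Both are acyclic. Hence the coefficient of $(\square^i,\emptyset)$ defines quasi-isomorphisms from $C$ and from $C^\Sigma$ to $\Z[i]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moving}]
We treat the first cokernel, $Q(m)$. For the second, replace all polydiscs by the whole cubes. We have $Q_0(m)=0$. Let $i\ge1$ and let $\beta\in T_i(Y',2m)$ be a cycle whose facets all vanish in the cubical group $Q(2m)$. By \ref{no:cubical} it suffices to show that the image of $\beta$ in $Q(m)$ is a boundary.

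We may assume that $A/\fm$ is infinite. Otherwise we pass to the union of an infinite tower of finite \'etale local $A$-algebras of degrees prime to $n$. The polydiscs are compatible with this base change, and push-forward of cycles shows that it is injective on the homology of $Q(m)$.

\emph{Step 1: choice of the chains.}
Let $V$ run through the closures in $Y\times\square^i$ of the components of $\beta$. For each face $G$, apply Lemma \ref{lem:good} to the part of $V$ where the $x_H$, $H\in\Phi(G)$, are invertible. Here $W=Y\times\A^{J(G)}$, and the $x_H$ are the coordinates of the torus. Cutting by finitely many hyperplanes and triangulating, we find a fan $\Sigma$ as in \ref{no:monomial} whose cones in $\Q^{\Phi(G)}$ are good for all $V$ and $G$. By \eqref{eq:subdivide} and Lemma \ref{lem:small}, the identity is homologous to the image of a cycle $c_1\in C^\Sigma$. Let $\Psi$ be a finite set of cubes, closed under taking faces, which contains all cubes occurring in this homology.

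\emph{Step 2: choice of the parameters.}
Let $\sV$ be the smallest set of pairs $(F,V')$ which contains the $(\square^i,V)$ and is closed under passing to a face $F'\subset F$ and an irreducible component of $V'\cap(Y\times F')$. It is finite. We list finitely many flat maps $\psi:\sE\times E^\circ\to P$, each with a closed subset $V''\subset Y\times P$.
\begin{enumerate}
\item[(a)] For $\phi\in\Psi$, a face $E$ and $(F_E,V')\in\sV$, take the map of \eqref{eq:flat} and $V''=V'$.
\item[(b)] Let $(G,\sA)$ occur in $c_1$, and let $\sigma$ be the cone spanned by $\sA$. Then $\phi_{G,\sA}$ lifts to a map to $\A^{J(G)}\times\A_\sigma$. For a face $E$, let $\sigma_E$ be spanned by those $a$ with $\lambda_a=0$ on $E$. The lift sends $\sE\times E^\circ$ to $P=\A^{J(G)}\times O_{\sigma_E}$. This map is smooth, because the torus with coordinates $\e_H$ maps smoothly onto the orbit. Take $V''=V(\sigma_E)$.
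\end{enumerate}
By flatness, the inverse image of $V''$ in $Y\times\sE\times E^\circ$ has dimension at most $\dim V''+2i+\dim E-\dim P$.

Choose $N\ge1$ larger than $m$ times the degree of every monomial occurring in $\Psi$. We specialize the $2i$ parameters, one after the other, to elements $f^Nc$ with $c\in A^\times$. An irreducible set on which a parameter equals $f^Nc$ determines $c$ modulo $\fm$. Since $A/\fm$ is infinite, we can lower each of the finitely many dimension bounds by one at each step. We obtain a section of $\sE$, which we substitute from now on, such that for all items of the list
\begin{equation}\label{eq:generic}
\delta(p)\le\dim V''+\dim E-\dim P\qquad\text{if } p\in Y\times E^\circ,\ \psi(p)\in V''.
\end{equation}
Moreover every $\phi\in\Psi$ maps $\Omega_s(m)$ into $\Omega_i(2m)$. This follows from \ref{no:maps}, since each coordinate of $\phi$ either has degree at most two or is a polynomial over $A$ in the $f^m\lambda_a$.

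\emph{Step 3: pulling back.}
Let $\phi\in\Psi$, and let $p\in(Y'\times E^\circ)\cap\Omega_s(m)$ map to some $V$. Then $\phi(p)$ lies on a component $V'$ of $V\cap(Y\times F_E)$ which meets $(Y'\times\square^i)\cap\Omega_i(2m)$. So $\dim V'\le e+\dim F_E$, and \eqref{eq:generic} for (a) gives $\delta(p)\le e+\dim E$. Hence $\phi^*\beta\in T_s(Y',m)$ is defined. Its formation commutes with faces, and it is degenerate if $\phi$ is.

Suppose that $\phi$ has values in a facet $F$. By assumption $\beta|_F=\beta_1+n\beta_2$, where the components of $\beta_1$ and $\beta_2$ are components of $\beta|_F$ and those of $\beta_1$ have admissible closures. These closures occur in $\sV$. The estimate just made, now at all points $p$, shows that their pullbacks are admissible. So $\phi^*\beta=0$ in $Q(m)$.

Thus $\phi\mapsto\phi^*\beta$ carries the homology of Step 1 to a homology between $\beta$ and $c_1^*\beta$ in $Q(m)$.

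\emph{Step 4: the cycle $c_1^*\beta$.}
Let $\phi=\phi_{G,\sA}$ occur in $c_1$, and let $V_1$ be the closure of a component of $\phi^*\beta$. By Step 3, $V_1$ lies in no facet. So the lift in (b) maps its generic point to the torus part of some $V$, and maps $V_1$ into $V_\sigma$. A point $p\in V_1\cap(Y\times E^\circ)$ therefore maps to $V(\sigma_E)$. Since $\sigma_E$ is good, \eqref{eq:generic} gives
\[
\delta(p)\le(e+i-\dim\sigma_E)+\dim E-(i-\dim\sigma_E)=e+\dim E .
\]
So $V_1$ is admissible, and $c_1^*\beta=0$ in $Q(m)$.
\end{proof}

\section{A construction on relative curves}\label{sec:curves}

The usual rigidity argument joins two nearby sections, modulo $n$, by a family of divisors on a curve. We need the whole family to stay near the two sections. The finiteness argument which achieves this is the one used to contract curves in \cite[\S6.7]{BLR}.

\begin{lem}\label{lem:curve}
Let $(R,\fm_R)$ be a complete noetherian local $A$-algebra and $b\in\fm_R$ a non-zero-divisor. Let $W$ be a smooth $A$-scheme, and let $\tau_0,\tau\in W(R)$ be congruent modulo $n^2b$. Denote by $w\in W$ the common image of the closed point. There are a finite flat $R[s]$-scheme $\Gamma$ and an $A$-morphism $\Gamma\to W$ such that:
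\begin{enumerate}
\item the fiber of $\Gamma$ over $(\fm_R,s)$ maps to $w$;
\item as divisors on a smooth $R$-curve mapping to $W$,
\[
\Gamma_{s=b}-\Gamma_{s=0}=[\tau]-[\tau_0]+n(\gamma'-\gamma),
\]
where $\gamma,\gamma'$ are finite and flat over $R$ and their closed fibers map to $w$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $x=n^2b$. We may assume that $W$ is affine with \'etale coordinates $z:W\to\A^l_A$. Write $z(\tau)-z(\tau_0)=x\xi$ with $\xi\in R^l$. Let $C\to\Spec R[t]$ be the pullback of $W$ along $t\mapsto z(\tau_0)+t\xi$. It is affine and \'etale. It has sections $\sigma=(0,\tau_0)$ and $(x,\tau)$ through the same closed point, and its completed local ring there is $R[[t]]$. By Zariski's main theorem, $C$ is open in a scheme $\ol C$ finite over $\P^1_R$. Let $\sJ$ be the ideal of the reduced complement, and put $P=H^0(\ol C\setminus\sigma,\sJ)$. Laurent expansion along $\sigma$ gives an exact sequence
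\[
P\longrightarrow R((t))/R[[t]]\longrightarrow H^1(\ol C,\sJ).
\]
The last module is finite over $R$. So for some $N\ge1$ the sum map
\begin{equation}\label{eq:onto}
P\oplus R[[t]]\oplus\bigoplus_{j=1}^NRt^{-j}\longrightarrow R((t))
\end{equation}
is surjective.

Let $\hat P$ and $\Lambda$ be the $\fm_R$-adic completions of $P$ and $R((t))$. The element $b$ is a non-zero-divisor in $\Lambda\subset\prod_{j\in\Z}Rt^j$. Since $n^{2j}\binom{1/n}{j}\in\Z$, the binomial series defines $u\in1+b\Lambda$ with $u^n=1-x/t$. We claim that
\begin{equation}\label{eq:factor}
u=(1+b\psi_0)(1+bg_0)(1+bq_0)
\end{equation}
for some $\psi_0\in\hat P$, $g_0\in R[[t]]$ and $q_0\in\bigoplus_{j=1}^NRt^{-j}$. Indeed, the equation reads
\[
(u-1)/b=\psi_0+g_0+q_0+b\cdot(\text{a polynomial in }\psi_0,g_0,q_0).
\]
As $b\in\fm_R$, the surjectivity of \eqref{eq:onto} lets us correct a solution modulo $\fm_R^k$, by terms divisible by $\fm_R^k$, to a solution modulo $\fm_R^{k+1}$.

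Put $g=1+bg_0$ and $q=t^N(1+bq_0)$. The polynomial $q$ is monic and congruent to $t^N$ modulo $b$. It defines a relative Cartier divisor $\gamma=\Spec R[[t]]/(q)$ on $C$, finite over $R$. Put $D_0=\sigma+n\gamma$. Since $\hat P$ is closed under multiplication, $(1+b\psi_0)^n=1+b\psi$ with $\psi\in\hat P$. The $n$-th power of \eqref{eq:factor} gives
\begin{equation}\label{eq:divisor}
tq^n(1+b\psi)=(t-x)\,t^{nN}g^{-n}.
\end{equation}
The right side is congruent to $tq^n$ modulo $bR[[t]]$, so $tq^n\psi\in R[[t]]$. Modulo $\fm_R^k$ the divisor $D_0$ is supported on $\sigma$. Hence $\psi$ defines compatible global sections of the sheaves $\sJ(D_0)\otimes R/\fm_R^k$. By the theorem on formal functions, it comes from $H^0(\ol C,\sJ(D_0))$.

Let $\Gamma\subset\ol C\times\A^1$ be the zero scheme of the section $1+s\psi$ of $\sO(D_0)$. This section does not vanish outside $C\times\A^1$. So $\Gamma$ is proper and affine over $R[s]$, hence finite. It is locally defined by one equation in a smooth relative curve, hence flat. We have $\Gamma_{s=0}=\sigma+n\gamma$, which gives (1). The divisor $\Gamma_{s=b}$ has the same closed fiber, so it is determined by its equation \eqref{eq:divisor} in $R[[t]]$. It equals $(x,\tau)+nN\sigma$. This is (2), with $\gamma'=N\sigma$.
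\end{proof}

\begin{no}\label{no:L}
Let $(A,f)$ be as in \ref{no:setting}, with $f^v\in nA$. Assume that $A$ is a subring of a field $\kappa$ and that $f\ne0$. Let $\sF$ be a homotopy invariant presheaf with transfers on smooth $\kappa$-schemes, with $n\sF=0$. For a filtered colimit $R=\varinjlim R_\nu$ of smooth $A$-algebras we write
\[
\sF(R)=\varinjlim\sF(\Spec\kappa\otimes_AR_\nu).
\]
Homotopy invariance and the action of finite flat correspondences extend to such algebras by passage to the limit. If $R$ is local and $A\to R$ is a local map, put
\[
R\langle i\rangle=R[y_1,\dots,y_i]_{(\fm_R,y)},\qquad L_i(R,m)=\sF(R\langle i\rangle).
\]
The faces are given by $y_j\mapsto0$ and $y_j\mapsto f^m$, and the transition from $m'$ to $m$ by $y_j\mapsto f^{m'-m}y_j$. As in \ref{no:maps}, we get an extended cubical pro-group $L(R)$.
\end{no}

\begin{prop}\label{prop:rigid}
The inclusion $\sF(\Spec\kappa)=L_0(A,m)\to L(A,m)$ is uniformly a pro-quasi-isomorphism.
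\end{prop}

\begin{proof}
Let $\hat A$ be the completion of $A$, and put $R_a=\hat A[[z_1,\dots,z_a]]$. As $A$ is excellent, $A\to R_a$ is regular. By Popescu's theorem \cite{Po}, $R_a$ is a filtered colimit, along local maps, of local rings $\sO_{W,w}$ of smooth $A$-schemes.

For $a=0$ each of these has residue field $A/\fm$, and so has a local retraction to the henselian ring $A$. Hence $\sF(A)\to\sF(\hat A)$ and $H_iL(A,m)\to H_iL(\hat A,m)$ are injective. Since $\sF(A)\to H_0L(A,m)$ is surjective, it suffices to show that $\sF(\hat A)\to L(\hat A)$ is a pro-quasi-isomorphism.

Fix $m$, and let $\tau,\tau_0:R_a\to R_a$ be given by $z\mapsto f^{m+2v}z$ and $z\mapsto0$. We claim that
\begin{equation}\label{eq:claim}
\tau\text{ and }\tau_0\text{ induce the same maps on }\sF(R_a)\text{ and on }H_*L(R_a,m).
\end{equation}
It is enough to check this on classes coming from some $\sO_{W,w}$. The two resulting points of $W(R_a)$ are congruent modulo $n^2f^m$. We apply Lemma \ref{lem:curve} with $b=f^m$.

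For the first assertion, shrink $W$ beforehand so that the class is defined on $W_\kappa$. Its image under $\Gamma$ lies in $\sF(R_a[s])=\sF(R_a)$, and so has the same values at $s=0$ and $s=b$. The assertion follows from Lemma \ref{lem:curve}(2) and $n\sF=0$.

For the second, regard $s$ as the first variable of $R_a\langle1+i\rangle$. The base change of $\Gamma$ to this local ring is semilocal. By Lemma \ref{lem:curve}(1), its map to $W\times\A^i$ sends all closed points to $(w,0)$. It therefore factors through $\Spec\sO_{W,w}\langle i\rangle$. We obtain maps
\[
L_i(\sO_{W,w},m)\longrightarrow L_{1+i}(R_a,m)
\]
which commute with the faces and degeneracies in the last $i$ variables. The two faces in the first variable are $s=0$ and $s=f^m=b$, and their difference is $\tau-\tau_0$. So these maps form a homotopy, and \eqref{eq:claim} is proved.

Consider now the pro-system of double complexes $M_{a,i}(m)=L_i(R_a,m)$, where faces and transition maps act on the $z_j$ as they do on the $y_j$. The transition from $2m+2v$ to $m$ acts on $R_a$ by $\tau$, whereas $\tau_0$ is a retraction onto $\hat A$. By \eqref{eq:claim}, the cubical pro-groups $a\mapsto\sF(R_a)$ and $a\mapsto H_iL(R_a)$ are constant. This has two consequences.
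\begin{enumerate}
\item[(i)] The map $\sF(\hat A)\to M_{\bullet,0}$ is a pro-quasi-isomorphism.
\item[(ii)] The map $L(\hat A)=M_{0,\bullet}\to\Tot M$ is a pro-quasi-isomorphism.
\end{enumerate}
The local maps $\hat A\langle a+i\rangle\to R_a\langle i\rangle$ define a map of double complexes $L_{a+i}(\hat A)\to M_{a,i}$. By Lemma \ref{lem:edges}, the map in (ii) agrees on homology with the composite
\[
L(\hat A)\longrightarrow M_{\bullet,0}\longrightarrow\Tot M .
\]
So the first arrow is injective on homology pro-groups. By (i), $H_iL(\hat A)=0$ for $i>0$, and the surjection $\sF(\hat A)\to H_0L(\hat A)$ is an isomorphism.
\end{proof}

\begin{rmk}\label{rmk:dvr}
If $A$ is a discrete valuation ring, the injection $\sF(A)\to\sF(\hat A)$ is bijective, as is well known. Indeed, a point of $W(\hat A)$ is then congruent modulo $n^2f$ to a point of $W(A)$, and we can argue as for the first assertion of \eqref{eq:claim}.
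\end{rmk}

\section{Proof of the main theorem}

\begin{no}\label{no:facts}
We use two standard facts about smooth schemes $W$ over a field. First, $W\mapsto\CH^r(W,b)$ is a homotopy invariant presheaf with transfers \cite[Lect.~17]{MVW}. Second, if $W$ is affine, these groups are computed by the subcomplex of cycles in good position with respect to any finite set of closed subschemes, and on this subcomplex restriction to a smooth member of the set induces the pullback. This is the moving lemma of Bloch and Levine; see loc.\ cit., and \cite[\S4]{Le94} for the passage from simplices to cubes.
\end{no}

\begin{lem}\label{lem:field}
Assume $f^v\in nA$, and let $\eta$ be a generic point of $Y$. Then $Z(\eta)/n\to T(\eta,m)/n$ is uniformly a pro-quasi-isomorphism.
\end{lem}

\begin{proof}
Put $\kappa=\kappa(\eta)$ and $r=\delta(\eta)-e$. We may replace $A$ by its image in $\kappa$. The fiber of $\Omega_a(m)$ over $\eta$ is $S_a(m)=\Spec\kappa\otimes_AA\langle a\rangle$, a filtered intersection of affine open subsets of $\square^a_\kappa$. Let $P_{a,b}(m)$ be the group of cycles of codimension $r$ with coefficients in $\Z/n$ on $S_a(m)\times\square^b$ which meet all faces of $\square^{a+b}$ properly.

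By \ref{no:facts}, the homology in the second index, as a cubical group in $a$, is an extension of $\CH^r(S_a(m),b-1)[n]$ by $\CH^r(S_a(m),b)/n$. Proposition \ref{prop:rigid} applies to both. The spectral sequence of the double complex then shows that
\begin{equation}\label{eq:column}
Z(\eta)/n=P_{0,\bullet}\longrightarrow\Tot P
\end{equation}
is a pro-quasi-isomorphism.

Let $\iota:T(\eta,m)/n=P_{\bullet,0}(m)\to\Tot P(m)$ be the inclusion. Restriction of cycles along $S_{a+b}(m)\subset S_a(m)\times\square^b$ is a left inverse of $\iota$. On the other hand, we have a map of double complexes $Z_{a+b}(\eta)/n\to P_{a,b}$. By Lemma \ref{lem:edges}, the map \eqref{eq:column} agrees on homology with
\[
Z(\eta)/n\longrightarrow T(\eta,m)/n\xrightarrow{\ \iota\ }\Tot P .
\]
So $\iota$ is both injective and surjective on homology pro-groups, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
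We use induction on $d$, starting with the empty scheme. Let $Y'$ be the finite set of points of $Y$ of dimension $d$. Let $Z^<$ and $K^<(m)$ be the unions of the $Z(Y_1)$ and of the $K(Y_1,m)$, for $Y_1\subset Y$ closed of dimension less than $d$. We have a commutative square
\[
\begin{array}{ccc}
Z(Y)/Z^<&\longrightarrow&Z(Y')\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
Z(Y)/(Z^<+K(Y,m))&\longrightarrow&T(Y',m).
\end{array}
\]
The horizontal maps are injective, and the left map is surjective with kernel $K(Y,m)/K^<(m)$. All subgroups involved are spanned by subsets of the natural bases, so these statements remain true modulo $n$.

Modulo $n$, the horizontal maps are uniformly pro-quasi-isomorphisms by Proposition \ref{prop:moving}, and so is the right map by Lemma \ref{lem:field}. Hence $(K(Y,m)/K^<(m))/n$ is uniformly pro-acyclic. The same holds for $K^<(m)/n$, by induction and \ref{no:uniform}. This proves the first assertion. The second follows from Lemma \ref{lem:compare}.
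\end{proof}

\begin{no}\label{no:BLU}
We recall what is needed about Bloch's complexes. Let $U$ be smooth over $B$, with $n$ invertible on $U$. Then $\Z(r)_U/n\cong\tau^{\le r}R\alpha_*\mu_n^{\otimes r}$, and the sheaves $R^q\alpha_*\mu_n^{\otimes r}$ have Gersten resolutions. This is \cite{GL} and \cite[Thm.~1.2]{Ge}, combined with the norm residue theorem \cite{Vo}. If $B$ is local, the cycle complex of $U$ computes the Nisnevich hypercohomology of $\Z(r)_U$; see \cite{Le01} and \cite[\S3]{Ge}. These references use simplices. The comparison with cubes in \cite[\S4]{Le94} uses only homotopy invariance and general translations, and applies over a local base.
\end{no}

\begin{proof}[Proof of Theorem \ref{thm:BL}]
The \'etale cohomology of a henselian local ring is that of its closed point. Hence $R\alpha_*j_!=j_!R\alpha_*$, and the first isomorphism follows from \ref{no:BLU}.

The cokernel of the injection $j_!\Z(r)_U/n\to\Z(r)_{X|mD}/n$ is supported on $D$. Let $x\in D$, let $A=\sO^h_{X,x}$, and let $f$ be a local equation of $D$. The ring $A$ is excellent and equidimensional. By passage to the limit over Nisnevich neighborhoods, the stalk of the cokernel at $x$ is
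\[
z_e(\Spec A|mD,\,2r-\bullet)/n,\qquad e=\dim A-r .
\]
Since $X$ is quasi-compact and $n$ is invertible on $U$, we have $f^v\in nA$ with $v$ independent of $x$. Also $\dim A\le\dim X$. By Theorem \ref{thm:main} and Lemma \ref{lem:compare}, in each degree and for each $m$ a single transition map kills the cohomology of all these stalks. This proves the assertion on pro-systems.

Over a field, Miyazaki's theorem \cite{Miy} says that the inclusions $z^r(X'|m'D,\bullet)/n\to z^r(X'|mD,\bullet)/n$ are quasi-isomorphisms for $n$ invertible in the field; here $X'$ is any \'etale $X$-scheme of finite type. So the transition maps on cohomology sheaves are isomorphisms, and the assertion holds for each $m$. The last statement follows by \'etale sheafification.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CFT}]
Let $j_B:B[1/N]\to B$ be the inclusion. At a prime dividing $N$, the Nisnevich stalk of $\pi_*\Z(r)_{X|mD}\otimes\Z/n$ is the cycle complex with modulus of a proper scheme over a henselian discrete valuation ring. By Theorem \ref{thm:main} these stalks are pro-acyclic. Together with \ref{no:BLU}, this gives a pro-quasi-isomorphism
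\[
j_{B!}R\pi_*\tau^{\le r}R\alpha_*\mu_n^{\otimes r}\longrightarrow\{\pi_*\Z(r)_{X|mD}\otimes\Z/n\}_m .
\]
As $B_\Nis$ has cohomological dimension one, it induces isomorphisms of pro-groups on hypercohomology. Without the truncation, the left side computes $H^*(X_\et,j_!\mu_n^{\otimes r})$, by proper base change. By our assumption on $F$ and $n$, the residue fields of \'etale $U$-schemes have cohomological dimension at most $d+1$ at the primes dividing $n$. So the truncation has no effect if $r>d$.

Let $r=d$. The cone of the truncation is $\sH[-d-1]$, where $\sH=R^{d+1}\alpha_*\mu_n^{\otimes d}$. It remains to show that
\begin{equation}\label{eq:Kato}
H^p(B_\Nis,j_{B!}R\pi_*\sH)=0\qquad\text{for }p\le d-1 .
\end{equation}
By excision, these are the cohomology groups of the fiber of
\[
R\Gamma(U,\sH)\longrightarrow\bigoplus_{\fp\mid N}R\Gamma(U_{F_\fp},\sH),
\]
where $F_\fp$ is the henselization of $F$ at $\fp$. We may take the completion instead, by Remark \ref{rmk:dvr} applied to the homotopy invariant presheaves with transfers $W\mapsto H^p(U_{F_\fp}\times W,\sH)$. The Gersten resolutions identify $H^p(U,\sH)$ and $H^p(U_{F_\fp},\sH)$ with the Kato homology groups $KH_{d-p}(U,\Z/n)$ and $KH_{d-p-1}(U_{F_\fp},\Z/n)$.

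Now $U$ is regular, proper and flat over $B[1/N]$, and $n$ is invertible on it. In this situation the cohomological Hasse principle of Kerz and Saito \cite{KS12} states that
\[
KH_a(U,\Z/n)\longrightarrow\bigoplus_{\fp\mid N}KH_{a-1}(U_{F_\fp},\Z/n)
\]
is bijective for $a\ge2$ and injective for $a=1$; the infinite places do not contribute under our assumption. This is \eqref{eq:Kato}. The last formula of the theorem follows from the Artin--Verdier duality between $H^{2d-i}(X_\et,j_!\mu_n^{\otimes d})$ and $H^{i+1}(U_\et,\Z/n)$, see \cite[II, \S7]{Mil}.
\end{proof}

\end{document}
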